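\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\ep}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}
\newcommand{\bet}{\beta_1^{(2)}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ra}{Rad}
\DeclareMathOperator{\Tr}{Tr}

\title{Selflessness and the first $\ell^2$-Betti number of a group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the reduced $C^*$-algebra of a countable group with positive first $\ell^2$-Betti number has stable rank one and strict comparison, and that it is selfless if the group has no non-trivial finite normal subgroup. More generally, selflessness holds for every non-amenable ICC group with an unbounded quasi-cocycle into its regular representation. In these groups Powers averaging can be carried out at a uniform rate, using the powers of a single element. It also follows that a group which satisfies a non-trivial law has vanishing first $\ell^2$-Betti number.
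\end{abstract}

\section{Introduction}

\noindent Powers, \cite{Pow}, obtained simplicity and uniqueness of the trace for the reduced $C^*$-algebra of a free group by averaging over conjugates. Forty years later, following the work of Kalantar--Kennedy, \cite{KK}, and Breuillard--Kalantar--Kennedy--Ozawa, \cite{BKKO}, Haagerup, \cite{Haa}, and Kennedy, \cite{Ken}, showed that such averaging is possible in every $C^*$-simple group. Their arguments give no control over the number of conjugates needed, and the finer structure of $C^*_\lambda(G)$ has remained out of their reach. Consider the following conditions on a non-trivial group $G$:
\begin{itemize}
\item[(a)] $C^*_\lambda(G)$ is simple,
\item[(b)] $C^*_\lambda(G)$ is simple, has stable rank one and has strict comparison,
\item[(c)] $C^*_\lambda(G)$ is selfless in the sense of Robert, \cite{Rob}.
\end{itemize}
Then (c) implies (b), which implies (a). Whether (a) implies (c) is one of the main open questions in the subject, see \cite[Problem XCI]{STW}.

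For free groups, stable rank one is due to Dykema, Haagerup and R\o rdam, \cite{DHR}, and selflessness to Amrutam, Gao, Kunnawalkam Elayavalli and Patchell, \cite{AGKP}. Ozawa, \cite{Oza}, proved (c) for groups with a topologically free extreme boundary and for the $C^*$-simple acylindrically hyperbolic groups. Further classes are treated in \cite{Vig}, \cite{AF}, \cite{Ari} and \cite{BG}. These results start from a concrete geometric or dynamical model for the group.

In this article we prove (c) under a purely cohomological assumption. Our main result, Theorem~\ref{thm:A}, says that \emph{every non-amenable group which has an unbounded quasi-cocycle into its regular representation, and no non-trivial finite normal subgroup, is selfless}. The quasi-cocycle assumption holds for acylindrically hyperbolic groups, and also for all groups with $\bet(G)>0$. The latter include infinite torsion groups, \cite{Osin}, which have no loxodromic elements and no non-trivial extreme boundary, as well as finitely generated simple groups, \cite{OT}. For groups with $\bet(G)>0$ and no non-trivial finite normal subgroup, $C^*$-simplicity was known from \cite{BKKO}. We obtain stable rank one and strict comparison for \emph{all} groups with $\bet(G)>0$ (Theorem~\ref{thm:B}). We do not settle whether (a) implies (c) in general.

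What we actually show is that the retractions $G*\mathbb Z\to G$ can be chosen to converge strongly. This has a group-theoretic consequence: a group satisfying a non-trivial law has $\bet(G)=0$. In particular, this is so for the free Burnside groups of every exponent. The case of large prime exponents is a theorem of Feldkamp and Kionke, \cite{FK}.

The proof has two parts. In Section~\ref{sec:3} we find an element $t$, by running a long random walk, at which the value of the quasi-cocycle is almost orthogonal to its translates. A dimension count then shows that the edges $(x,xt)$ form almost no cycles. This count is in the spirit of the isoperimetric inequality of Lyons, Pichot and Vassout, \cite{LPV}. In Section~\ref{sec:4} we orient almost all of these edges and transfer the orientation to the Bass--Serre tree of $G*\mathbb Z$. The orientation takes over the role of the extreme boundary in \cite{Oza}, from where the idea of passing to a compactified tree is borrowed.

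\section{Selfless algebras and quasi-cocycles}

\noindent All groups are countable and discrete. We write $\lambda$ for the left-regular representation, $\tau_0$ for the canonical trace, and $\ra(G)$ for the amenable radical of $G$. The symbols $\odot$ and $\otimes$ denote the algebraic and the minimal tensor product.

Let $A\ne\C$ be a separable unital $C^*$-algebra with a faithful tracial state, and let $A*C(\T)$ be the reduced free product, taken with respect to Haar measure on $\T$. By \cite[Theorem 2.6]{Rob}, $A$ is \emph{selfless} if and only if the diagonal embedding of $A$ into a norm ultrapower $A^\cU$ extends to a trace-preserving embedding $A*C(\T)\to A^\cU$. The following is \cite[Theorem 3.1]{Rob}.

\begin{theorem}[Robert]\label{thm:Robert}
A selfless tracial $C^*$-algebra is simple, has a unique tracial state, has stable rank one and has strict comparison.
\end{theorem}

\noindent Let $\cK$ be a Hilbert space, and let $G$ act on $\ell^2(G;\cK)$ by left translation, written $\xi\mapsto g\xi$. A map $b\colon G\to\ell^2(G;\cK)$ is a \emph{quasi-cocycle} if its defect
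$$\Delta=\sup_{g,h\in G}\|b(gh)-b(g)-g\,b(h)\|$$
is finite. Let $\cD$ be the class of non-amenable groups which admit an unbounded quasi-cocycle into $\ell^2(G;\cK)$ for some $\cK$. Up to the multiplicity $\cK$ and the exclusion of amenable groups, this is the class $\cD_{\rm reg}$ of Thom, \cite{Thom}. It contains the acylindrically hyperbolic groups, see \cite{Ham} and \cite{HO}. The next statement combines \cite{CG} with \cite[Corollary 2.4]{PT}.

\begin{theorem}[Cheeger--Gromov, Peterson--Thom]\label{thm:betti}
Let $G$ be a group with $\bet(G)>0$. Then $G$ is non-amenable, $\ra(G)$ is finite, and there is an unbounded cocycle $G\to\ell^2(G)$. In particular, $G\in\cD$.
\end{theorem}

\noindent Positivity of $\bet$ passes to subgroups of finite index and to quotients by finite normal subgroups. Recall also Kesten's theorem: a non-amenable group carries finitely supported probability measures $\nu$ with $\|\lambda(\nu)\|$ arbitrarily small.

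The lemma below is a version of a known fact, cf.\ \cite{Thom}. We give the short proof.

\begin{lemma}\label{lm:icc}
A group $G\in\cD$ with no non-trivial finite normal subgroup is ICC.
\end{lemma}

\begin{proof}
Let $H$ be the normal subgroup generated by a finite conjugacy class. Its centralizer $Z$ has finite index in $G$, so $Z$ is non-amenable. Let $b$ be an unbounded quasi-cocycle. Expanding $b(yh)=b(hy)$ gives
\begin{equation}\label{eq:comm}
\|(1-h)b(y)-(1-y)b(h)\|\le2\Delta,\qquad y\in Z,\ h\in H.
\end{equation}
Average over $y$ with respect to a finitely supported probability measure $\nu$ on $Z$ with $\|\lambda(\nu)\|\le1/2$. This shows that $b$ is bounded on $H$, say by $M$. By \eqref{eq:comm} again, $\|(1-h)b(y)\|\le2M+2\Delta$ for all $y\in Z$ and $h\in H$. If $H$ were infinite, we could let $h\to\infty$, so that $h\,b(y)\to0$ weakly. Then $b$ would be bounded on $Z$, and hence on $G$. Thus $H$ is finite, and therefore trivial.
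\end{proof}

\section{Groups with an unbounded quasi-cocycle}\label{sec:3}

\noindent In this section we show that ICC groups in $\cD$ contain elements of the following kind.

\begin{definition}
Let $F\subseteq G$ be finite and let $\ep>0$. An element $t\in G$ is \emph{$(F,\ep)$-free} if, for all finite sets $E,Y\subseteq G$,
$$E\cup Et\subseteq YF\quad\Longrightarrow\quad|Y|\ge(1-\ep)|E|.$$
\end{definition}

\noindent Informally, a graph made of edges $(x,xt)$ cannot have many more edges than vertices, even after $F$-close vertices have been merged.

We first estimate how much the path of a random walk can overlap with its own translates. Let $\mu$ be a probability measure on $G$, let $s_1,s_2,\dots$ be independent with law $\mu$, and put $w_j=s_1\cdots s_j$ and $w_0=e$. For a finite set $L\subseteq G$, define
$$N_\ell(h)=\big|\{(i,j)\mid0\le i,j<\ell,\ w_j^{-1}hw_i\in L\}\big|,\qquad
Q_\ell=\sup_E\frac1{|E|}\sum_{\substack{x,y\in E\\x\ne y}}N_\ell(x^{-1}y)^2,$$
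where $E$ runs over the non-empty finite subsets of $G$.

\begin{lemma}\label{lm:overlap}
If $G$ is ICC, $\mu$ has full support and $\|\lambda(\mu)\|\le1/2$, then $\E\,Q_\ell=o(\ell^2)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $W_\ell=\sum_{j<\ell}\lambda(w_j)$. We show, by van der Corput's trick, that
\begin{equation}\label{eq:W}
\E\|W_\ell\|^2=o(\ell^2).
\end{equation}
Fix $m\ge1$ and let $Z_j=\frac1m\sum_{i=1}^m\lambda(w_j^{-1}w_{j+i})$. Then
$$\|W_\ell\|\le2m+\Big\|\sum_{j<\ell}\lambda(w_j)Z_j\Big\|\le2m+\ell\,\Big\|\frac1\ell\sum_{j<\ell}Z_j^*Z_j\Big\|^{1/2}.$$
We have $Z_j^*Z_j=\lambda(p_j)$, where $p_j$ is a probability measure on $G$ given by a fixed function of $s_{j+1},\dots,s_{j+m}$. By the ergodic theorem, $\frac1\ell\sum_{j<\ell}p_j\to\E p_0$ pointwise on $G$, almost surely. As all these are probability measures, the convergence holds in $\ell^1(G)$. Moreover,
$$\|\lambda(\E p_0)\|\le\frac1{m^2}\sum_{i,i'=1}^m2^{-|i-i'|}\le\frac3m.$$
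Hence $\limsup\|W_\ell\|^2/\ell^2\le3/m$ almost surely, for every $m$. Since $\|W_\ell\|\le\ell$, this gives \eqref{eq:W}.

\emph{Step 2.} The number $N_\ell(h)^2$ counts the quadruples $(i,j,i',j')$ for which both $(i,j)$ and $(i',j')$ are counted by $N_\ell(h)$. Fix $R\ge1$. Call a quadruple \emph{close} if $(i',j')$ is within distance $R$, in each coordinate, of $(i,j)$ or of $(j,i)$. At most $2(2R+1)^2N_\ell(h)$ of the quadruples counted by $N_\ell(h)^2$ are close. Let $N'_\ell(h)$ be the number of the others.

Since $\sum_hN_\ell(h)\lambda(h)=\sum_{k\in L}W_\ell\lambda(k)W_\ell^*$, testing this operator on the indicator function of $E^{-1}$ gives $\sum_{x,y\in E}N_\ell(x^{-1}y)\le|L|\,\|W_\ell\|^2|E|$. Consequently,
\begin{equation}\label{eq:Q}
Q_\ell\le2(2R+1)^2|L|\,\|W_\ell\|^2+\sum_{h\ne e}N'_\ell(h).
\end{equation}

\emph{Step 3.} The expectation of the last sum in \eqref{eq:Q} is the sum, over $k,k'\in L$ and over all quadruples that are not close, of the probability of the event
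\begin{equation}\label{eq:event}
w_jkw_i^{-1}=w_{j'}k'w_{i'}^{-1}\ne e.
\end{equation}
Arrange the four indices as $n_1\le n_2\le n_3\le n_4$, and put $p=n_2-n_1$ and $q=n_4-n_3$. The event \eqref{eq:event} implies
$$(w_{j'}^{-1}w_j)\,k\,(w_i^{-1}w_{i'})=k'.$$
If $p>0$, then the increments $s_{n_1+1},\dots,s_{n_2}$ occur in exactly one of the two brackets. Given all other increments, the equation therefore prescribes the value of their product. Each value has probability at most $\|\lambda(\mu)^p\|\le2^{-p}$. The same argument applies to $s_{n_3+1},\dots,s_{n_4}$, so \eqref{eq:event} has probability at most $2^{-\max(p,q)}$. There are at most $24\ell^2$ quadruples with given $p$ and $q$. The quadruples with $\max(p,q)>R$ thus contribute at most $\delta_R\ell^2$, where
$$\delta_R=24|L|^2\sum_{m>R}(2m+1)2^{-m}.$$

Suppose now that $p,q\le R$. As the quadruple is not close, the pairs $\{n_1,n_2\}$ and $\{n_3,n_4\}$ must be $\{i,j\}$ and $\{i',j'\}$, and by symmetry we may take them in this order. Put
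$$a=w_{n_2}^{-1}w_jkw_i^{-1}w_{n_2},\qquad c=w_{n_3}^{-1}w_{j'}k'w_{i'}^{-1}w_{n_3},\qquad y=w_{n_2}^{-1}w_{n_3}.$$
These three random elements depend on disjoint sets of increments, and \eqref{eq:event} says that $ycy^{-1}=a\ne e$. Let $T$ be the $\mu$-average of the conjugation representation of $G$ on $\ell^2(G)$. With $m=n_3-n_2$, the probability of \eqref{eq:event} is
$$\theta(m)=\E\big[1_{a\ne e}\,\langle T^m\delta_c,\delta_a\rangle\big].$$
The function $\theta$ depends only on $k$, $k'$, $j-i$ and $j'-i'$, for which there are finitely many choices. A vector fixed by $T$ is invariant under conjugation, because $\mu$ has full support, and so it is a multiple of $\delta_e$, because $G$ is ICC. By the mean ergodic theorem and dominated convergence, $\sum_{m<\ell}\theta(m)=o(\ell)$. For given $m$, $j-i$ and $j'-i'$ there are at most $\ell$ such quadruples. Their total contribution is therefore $o(\ell^2)$.

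Together with \eqref{eq:W} and \eqref{eq:Q}, this gives $\limsup\E\,Q_\ell/\ell^2\le\delta_R$. Finally, $\delta_R\to0$ as $R\to\infty$.
\end{proof}

\noindent We now apply this to a random walk whose steps have a large quasi-cocycle value.

\begin{lemma}\label{lm:vector}
Let $G$ be a non-amenable ICC group, let $b\colon G\to\ell^2(G;\cK)$ be an unbounded quasi-cocycle, and let $C,\ep>0$. There exist $t\in G$ and $\zeta\in\ell^2(G;\cK)$ such that
\begin{enumerate}
\item $C+\|b(t)-\zeta\|\le\ep\|\zeta\|$,
\item $\sum_{x,y\in E}|\langle x\zeta,y\zeta\rangle|^2\le(1+\ep^2)\|\zeta\|^4|E|$, for all finite $E\subseteq G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a finitely supported probability measure $\nu$ with $\|\lambda(\nu)\|\le1/16$, and a probability measure $\nu'$ of full support with $\int\|b\|^2\,d\nu'<\infty$. Let $g\in G$, to be specified later. Take a finitely supported vector $\xi$ with $\|\xi-b(g)\|\le1$, and put $r=\|\xi\|$.

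Let $(s_j,\xi_j)$, $j\ge1$, be independent copies of the following random pair. With probability $15/16$ it is $(ug,u\xi)$, where $u$ has law $\nu$. With probability $1/16$ it is $(s,0)$, where $s$ has law $\nu'$. The law $\mu$ of $s_j$ has full support, and $\|\lambda(\mu)\|\le1/8$. Since $\|b(ug)-u\xi\|\le\|b(u)\|+\Delta+1$, there is a constant $c\ge1$, \emph{independent of $g$}, such that $\E\|b(s_1)-\xi_1\|^2\le c^2$. Put
$$w_j=s_1\cdots s_j,\qquad\zeta_\ell=\sum_{j=1}^\ell w_{j-1}\xi_j,\qquad R_\ell=b(w_\ell)-\zeta_\ell.$$

We first bound $\zeta_\ell$ from below. We have $\|\E\xi_1\|\le r/16$, so for $i<j$,
$$\big|\E\langle w_{i-1}\xi_i,w_{j-1}\xi_j\rangle\big|=\big|\langle\E[s_i^{-1}\xi_i],\lambda(\mu)^{j-i-1}\E\xi_1\rangle\big|\le8^{-(j-i-1)}r^2/16.$$
It follows that
\begin{equation}\label{eq:lower}
\E\|\zeta_\ell\|^2\ge\Big(\frac{15}{16}-\frac17\Big)r^2\ell\ge\frac{r^2\ell}2.
\end{equation}

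Next we bound $R_\ell$ from above. Let $R'_n$ be the copy of $R_n$ built from the pairs with indices $m+1,\dots,m+n$. It is independent of the first $m$ pairs, and
$$\|R_{m+n}-R_m-w_mR'_n\|\le\Delta.$$
Taking $m=1$ gives $\|\E R_{n+1}\|\le c+\Delta+\frac18\|\E R_n\|$. Hence $\|\E R_n\|\le a:=2(c+\Delta)$ for all $n$. Now take $n=m$, and write $v_m=(\E\|R_m\|^2)^{1/2}$. As $\E\langle R_m,w_mR'_m\rangle=\langle\E[w_m^{-1}R_m],\E R_m\rangle$, we get
$$v_{2m}\le(2v_m^2+2av_m)^{1/2}+\Delta\le\sqrt2\,v_m+a+\Delta.$$
Thus, whenever $\ell$ is a power of $2$,
\begin{equation}\label{eq:upper}
\E\|R_\ell\|^2\le c_1^2\ell,\qquad\text{where }c_1=c+3(a+\Delta).
\end{equation}
The constant $c_1$ does not depend on $g$. Since $b$ is unbounded, we can now fix $g$ so that $\ep^2r^2\ge8c_1^2$.

All the $\xi_j$ have norm at most $r$ and are supported in one finite set $S$. With $L=SS^{-1}$, we therefore have $|\langle h\zeta_\ell,\zeta_\ell\rangle|\le r^2N_\ell(h)$ for all $h\in G$. Lemma~\ref{lm:overlap} gives $\E\,Q_\ell^{1/2}=o(\ell)$. By \eqref{eq:lower} and \eqref{eq:upper}, the random variable
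$$\ep^2\|\zeta_\ell\|^2-2C^2-2\|R_\ell\|^2-\ep r^2Q_\ell^{1/2}$$
has expectation at least $2c_1^2\ell-o(\ell)$ along the powers of $2$. So it is positive for some $\ell$ and some outcome. For that outcome, let $t=w_\ell$ and $\zeta=\zeta_\ell$. Then $(C+\|R_\ell\|)^2\le\ep^2\|\zeta\|^2$, which is (i), and $r^4Q_\ell\le\ep^2\|\zeta\|^4$, which gives (ii).
\end{proof}

\begin{theorem}\label{thm:free}
Let $G$ be an ICC group in $\cD$. Then $G$ contains an $(F,\ep)$-free element for every finite $F\subseteq G$ and every $\ep>0$.
\end{theorem}

\begin{proof}
Let $b$ be an unbounded quasi-cocycle, and assume, as we may, that $F\ne\emptyset$ and $\ep<1$. Take $t$ and $\zeta$ from Lemma~\ref{lm:vector}, with $C=1+3\Delta+2\max_{a\in F}\|b(a)\|$. Suppose that $E\cup Et\subseteq YF$, and let $\Pi$ be the projection onto the span of $b(Y)$.

For $y\in Y$ and $a\in F$ we have $\|b(ya)-b(y)\|\le\|b(a)\|+\Delta$. Also, $x\,b(t)$ is within $\Delta$ of $b(xt)-b(x)$. Hence, for $x\in E$,
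$$\|(1-\Pi)x\zeta\|\le C+\|b(t)-\zeta\|\le\ep\|\zeta\|.$$
Let $\Sigma$ be the sum, over $x\in E$, of the projections onto the lines $\C\,x\zeta$. Then $\Tr(\Pi\Sigma)\ge(1-\ep^2)|E|$, while $\Tr(\Sigma^2)\le(1+\ep^2)|E|$ by Lemma~\ref{lm:vector}(ii). The Cauchy--Schwarz inequality gives
$$|Y|\ge\Tr(\Pi)\ge\frac{(1-\ep^2)^2}{1+\ep^2}\,|E|\ge(1-3\ep^2)|E|.$$
So $t$ is $(F,3\ep^2)$-free. As $\ep$ was arbitrary, the theorem follows.
\end{proof}

\section{Selflessness and strong convergence}\label{sec:4}

\noindent We now turn $(F,\ep)$-free elements into norm estimates. No quasi-cocycle is used in this part of the argument.

Let $F\subseteq G$ be a finite symmetric set containing $e$, and let $t\in G$. We think of each $x\in G$ as an edge with two \emph{ends} $(x,0)$ and $(x,1)$, where $(x,i)$ has \emph{position} $xt^i$. Two distinct ends are \emph{adjacent} if their positions $y,y'$ satisfy $y^{-1}y'\in F$. An \emph{orientation} of a set of edges selects one end of each edge, called its \emph{head}. It is \emph{$F$-separated} if no two heads are adjacent.

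\begin{lemma}\label{lm:orient}
If $t$ is $(F^3,\ep)$-free, then every finite set $E$ of edges has a subset $E'$, with $|E\setminus E'|\le6\ep|E|$, which admits an $F$-separated orientation.
\end{lemma}

\begin{proof}
We use induction on $|E|$. Suppose that some $x\in E$ has an end which is adjacent to no end of another edge in $E$. Then we apply the induction hypothesis to $E\setminus\{x\}$, and add $x$ with that end as its head.

Otherwise, the adjacency graph on the $2|E|$ ends has no isolated vertex. Call a component \emph{large} if it has at least three vertices, and let $n$ be the number of ends in large components. In each large component, choose a maximal family of disjoint connected three-element sets. What remains of the component splits into connected pieces with at most two vertices, each adjacent to a chosen triple. So every end in a large component is within graph distance $3$ of the middle vertex of a chosen triple.

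Let $Y$ consist of the positions of these middle vertices, together with the position of one end from each two-element component. Then $E\cup Et\subseteq YF^3$, and hence
$$(1-\ep)|E|\le|Y|\le\frac n3+\frac{2|E|-n}2=|E|-\frac n6.$$
Thus $n\le6\ep|E|$. Let $E'$ be the set of edges with no end in a large component. Regarding the two-element components as vertices, $E'$ is a multigraph of degree at most two, so it is a disjoint union of paths and cycles. Orient each of them consistently. Then each component contains at most one head.
\end{proof}

\noindent We shall need a weighted form of this lemma.

\begin{lemma}\label{lm:weights}
For each $F$ and each $\delta>0$ there is $\ep>0$ with the following property. If $t$ is $(F^3,\ep)$-free and $f\colon G\to[0,\infty)$ is finitely supported, then there is a set $E'$ of edges which admits an $F$-separated orientation and satisfies $\sum_{x\notin E'}f(x)\le\delta\|f\|_1$.
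\end{lemma}

\begin{proof}
Choose $\Lambda>1$, an integer $M\ge2$, and $\ep>0$, in this order, so that each of $4|F|/\Lambda$, $1/M$ and $6\ep\Lambda^M$ is at most $\delta/3$. The \emph{level} of an edge $x$ with $f(x)>0$ is $\lfloor\log_\Lambda f(x)\rfloor$. The levels in some residue class modulo $M$ carry total weight at most $\|f\|_1/M$, and we discard their edges. The remaining edges fall into bands of $M-1$ consecutive levels. Weights in the same band differ by a factor of at most $\Lambda^M$, and weights in different bands differ by a factor of at least $\Lambda$.

Apply Lemma~\ref{lm:orient} to each band. This discards weight at most $6\ep\Lambda^M\|f\|_1$. Finally, discard every edge which has an end adjacent to an end of an edge in a higher band. Each position carries exactly two ends, so each edge causes at most $4|F|$ lighter edges to be discarded. The weight lost in this step is at most $4|F|\,\|f\|_1/\Lambda$. The orientation of the edges that are left is $F$-separated.
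\end{proof}

\noindent We allow a twist, since it is needed to handle finite normal subgroups. Let $\sigma$ be a normalized $\T$-valued $2$-cocycle on $G$. We realize $A=C^*_\lambda(G,\sigma)$ on $\ell^2(G)$ as the $C^*$-algebra generated by the unitaries
$$(u_g\xi)(x)=\sigma(x,g)\,\xi(xg).$$
Let $\Gamma=G*\langle z\rangle$, where $z$ has infinite order, and identify $z$ with the generator of $C(\T)$. For $\gamma\in\Gamma$, let $v_\gamma\in A*C(\T)$ be the corresponding reduced word in the $u_g$ and the powers of $z$. The $v_\gamma$ form an orthonormal basis for the GNS space of the trace, and $v_\gamma v_{\gamma'}\in\T v_{\gamma\gamma'}$. Let $\cA$ be their linear span. For $t\in G$, let
$$\varphi_t\colon\Gamma\to G,\qquad\Phi_t\colon\cA\to A$$
be the homomorphisms that fix the elements $g$, respectively $u_g$, and send $z$ to $t$, respectively $u_t$. Then $\Phi_t(v_\gamma)\in\T u_{\varphi_t(\gamma)}$.

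The Bass--Serre tree of $\Gamma$ has vertex set $\Gamma/G$ and edge set $\Gamma$. The edge $\gamma$ has ends $(\gamma,0)$ and $(\gamma,1)$, where $(\gamma,i)$ lies at the vertex $\gamma z^iG$. A point $\omega\in\{0,1\}^\Gamma$ orients the tree, by declaring $(\gamma,\omega(\gamma))$ to be the head of $\gamma$. Let $X$ be the compact set of those $\omega$ for which each vertex carries at most one head. The group $\Gamma$ acts on $X$ by $(\gamma\omega)(\gamma')=\omega(\gamma^{-1}\gamma')$.

\begin{lemma}\label{lm:tree}
Let $B$ be a unital $C^*$-algebra, and let $\pi$ be a unital $*$-representation of $B\odot\cA$ on $H$ whose restriction to $B\odot\operatorname{span}\{u_g\}$ is contractive for the norm of $B\otimes A$. Suppose that there is a projection-valued Borel measure $P$ on $X$, with $P(X)=1$, which commutes with $\pi(B)$ and satisfies $\pi(v_\gamma)P(U)\pi(v_\gamma)^*=P(\gamma U)$ for all $\gamma$ and $U$. Then $\pi$ is contractive for the norm of $B\otimes(A*C(\T))$.
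\end{lemma}

\begin{proof}
Let $X_0$ be the invariant Borel set of those $\omega\in X$ for which some vertex carries no head. It suffices to treat the cases $P(X_0)=1$ and $P(X_0)=0$. Write $o$ for the vertex $G\in\Gamma/G$.

If the vertex $p$ carries no head, then induction on the distance from $p$ shows that every edge has its head at the end farther from $p$. So $X_0$ is a copy of $\Gamma/G$. If $P(X_0)=1$, then $H=\bigoplus_{p\in\Gamma/G}H_p$, with $\pi(v_\gamma)H_p=H_{\gamma p}$ and $\pi(B)H_p=H_p$. Let $\Theta$ be the canonical conditional expectation of $B\otimes(A*C(\T))$ onto $B\otimes A$. For $\eta\in H_o$ and $a\in B\odot\cA$ we have
$$\langle\pi(a)\eta,\eta\rangle=\langle\pi(\Theta(a))\eta,\eta\rangle.$$
This positive functional is continuous for the norm of $B\otimes(A*C(\T))$, so $\pi$ is contractive on the cyclic subspace generated by $\eta$. These cyclic subspaces span $H$, and hence $\pi$ is contractive.

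Now suppose that $P(X_0)=0$. For $\omega\notin X_0$, each vertex $p$ is the start of a geodesic ray, obtained by repeatedly following the edge whose head lies at the current vertex. Let $r_m(p,\omega)\subseteq\Gamma$ be the set of its first $m$ edges. For two neighbouring vertices, one of the two rays consists of the connecting edge followed by the other ray. Therefore $|r_m(p,\omega)\,\triangle\,r_m(p',\omega)|\le2d(p,p')$. Define isometries $V^p_m\colon H\to\ell^2(\Gamma)\otimes H$ by
$$V^p_m\eta=m^{-1/2}\sum_{\gamma\in\Gamma}\delta_\gamma\otimes P\big(\{\omega\notin X_0\mid\gamma\in r_m(p,\omega)\}\big)\eta.$$
They intertwine the actions of $B$, and they satisfy
$$(\lambda(\gamma)\otimes\pi(v_\gamma))V^p_m=V^{\gamma p}_m\pi(v_\gamma),\qquad\|V^p_m-V^{p'}_m\|^2\le2d(p,p')/m.$$
Let $\tilde\pi$ be the representation $y\otimes v_\gamma\mapsto\lambda(\gamma)\otimes\pi(y\otimes v_\gamma)$ of $B\odot\cA$. Then $(V^o_m)^*\tilde\pi(a)V^o_m\to\pi(a)$ in norm, for all $a\in B\odot\cA$. By Fell's absorption principle, the unitary $\delta_\gamma\otimes\eta\mapsto\delta_\gamma\otimes\pi(v_\gamma)\eta$ identifies $\tilde\pi$ with the tensor product of the GNS representation of $A*C(\T)$ and $\pi|_B$. So $\tilde\pi$ is contractive, and hence so is $\pi$.
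\end{proof}

\begin{theorem}\label{thm:strong}
Let $G$ be a non-trivial group which contains an $(F,\ep)$-free element for every finite $F\subseteq G$ and every $\ep>0$. Then there is a sequence $(t_n)$ in $G$ such that:
\begin{enumerate}
\item for each $\gamma\in\Gamma\setminus\{e\}$, we have $\varphi_{t_n}(\gamma)\ne e$ for all large $n$,
\item for each $2$-cocycle $\sigma$, each unital $C^*$-algebra $B$ and each $a\in B\odot\cA$,
$$\lim_{n\to\infty}\|(\id\otimes\Phi_{t_n})(a)\|_{B\otimes A}=\|a\|_{B\otimes(A*C(\T))}.$$
\end{enumerate}
In particular, $C^*_\lambda(G,\sigma)$ is selfless for every $\sigma$.
\end{theorem}

\begin{proof}
Choose finite symmetric sets $F_n\ni e$ increasing to $G$, and non-empty finite sets $S_n$ increasing to $\Gamma$. By assumption there are elements $t_n$ for which the conclusion of Lemma~\ref{lm:weights} holds with $F=F_n$ and $\delta=(n|S_n|)^{-1}$. Write $\varphi_n=\varphi_{t_n}$.

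We first prove that the upper limit in (ii) is at most $\|a\|$. Represent $B$ faithfully and unitally on a Hilbert space $\cK$, and let $\pi_n=\id\otimes\Phi_{t_n}$, acting on $\ell^2(G;\cK)$. Choose finitely supported unit vectors $\xi_n$ with $\|\pi_n(a)\xi_n\|\ge\|\pi_n(a)\|-1/n$. Apply Lemma~\ref{lm:weights} to the weight
$$f_n(x)=\sum_{\gamma\in S_n}\|\xi_n(x\varphi_n(\gamma)^{-1})\|^2,\qquad\|f_n\|_1=|S_n|.$$
We obtain a set $E_n$ of edges with an $F_n$-separated orientation, such that $\sum_{x\notin E_n}f_n(x)\le1/n$. Define $\kappa_n\colon G\to\{0,1,*\}$ by letting $(x,\kappa_n(x))$ be the head of $x$ if $x\in E_n$, and $\kappa_n(x)=*$ otherwise.

Let $\Omega=\{0,1,*\}^\Gamma$, with the shift action, so that $X\subseteq\Omega$. For $x\in G$, define $\omega_{n,x}\in\Omega$ by $\omega_{n,x}(\gamma)=\kappa_n(x\varphi_n(\gamma))$. For $\psi\in C(\Omega)$, let $M_n(\psi)$ be multiplication by the function $x\mapsto\psi(\omega_{n,x})$ on $\ell^2(G;\cK)$. The representation $M_n$ commutes with $B$. Since $\omega_{n,x\varphi_n(\gamma)}=\gamma^{-1}\omega_{n,x}$, we also have
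$$\pi_n(v_\gamma)M_n(\psi)\pi_n(v_\gamma)^*=M_n(\psi\circ\gamma^{-1}).$$

Fix a free ultrafilter $\cU$. On the Hilbert space ultrapower of $\ell^2(G;\cK)$, the $\pi_n$ and the $M_n$ define representations $\pi$ and $M$ with the same properties, and the $\xi_n$ define a unit vector $\xi$. Let $P$ be the spectral measure of $M$. We claim that $P(X)\xi=\xi$. The set $\Omega\setminus X$ is the union of countably many clopen sets $U$, of the following two types, and it is enough to show that $M_n(1_U)\xi_n\to0$ for each of them.

The first type is $U=\{\omega\mid\omega(\gamma)=*\}$. As soon as $\gamma\in S_n$,
$$\|M_n(1_U)\xi_n\|^2=\sum_{x\notin E_n}\|\xi_n(x\varphi_n(\gamma)^{-1})\|^2\le\frac1n.$$
The second type is $U=\{\omega\mid\omega(\gamma)=i,\ \omega(\gamma')=i'\}$, where $(\gamma,i)$ and $(\gamma',i')$ are distinct ends at the same vertex. This means that $\gamma'z^{i'}=\gamma z^ig$ for some $g\in G$, where $g\ne e$ or $i\ne i'$. For any $x\in G$, the ends $(x\varphi_n(\gamma),i)$ and $(x\varphi_n(\gamma'),i')$ are then distinct, and their positions differ by right multiplication by $g$. As soon as $g\in F_n$, they cannot both be heads, and so $M_n(1_U)=0$. This proves the claim.

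The range of $P(X)$ is invariant under $\pi$. On $B\odot\operatorname{span}\{u_g\}$ every $\pi_n$ is the defining representation, so $\pi$ is contractive there. Lemma~\ref{lm:tree} now gives
$$\lim_\cU\|\pi_n(a)\|=\|\pi(a)\xi\|\le\|a\|.$$
As $\cU$ was arbitrary, $\limsup\|\pi_n(a)\|\le\|a\|$.

Apply this with $B=\C$ and $\sigma=1$. For each $\cU$, it shows that $\lambda(\gamma)\mapsto\lim_\cU\tau_0(\lambda(\varphi_n(\gamma)))$ extends to a tracial state on $C^*_\lambda(\Gamma)$. The reduced $C^*$-algebra of the free product $G*\mathbb Z$ has a unique tracial state, by \cite{PS}. This proves (i).

By (i), $\varphi_n$ is eventually injective on each finite subset of $\Gamma$. Testing on finitely supported vectors, we get $\liminf\|\pi_n(a)\|\ge\|a\|$, which completes the proof of (ii). Finally, by (i) and (ii), the maps $\Phi_{t_n}$ define a trace-preserving embedding $A*C(\T)\to A^\cU$ which extends the diagonal embedding of $A$.
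\end{proof}

\noindent In the terminology of \cite{Oza}, the presence of the coefficient algebra $B$ in (ii) says that $C^*_\lambda(G,\sigma)$ is \emph{completely} selfless. Theorems~\ref{thm:free} and~\ref{thm:strong} give the following sharpening of the averaging property of \cite{Haa} and \cite{Ken}.

\begin{corollary}\label{cor:average}
Let $G$ be an ICC group in $\cD$. For all contractions $x_1,\dots,x_k\in C^*_\lambda(G)$ with $\tau_0(x_i)=0$, all $m\ge1$ and all $\ep>0$, there exists $s\in G$ such that
$$\Big\|\frac1m\sum_{j=1}^m\lambda(s^j)x_i\lambda(s^j)^*\Big\|<\frac2{\sqrt m}+\ep,\qquad i=1,\dots,k.$$
\end{corollary}

\begin{proof}
We use Powers' estimate in $C^*_\lambda(\Gamma)$. Let $P_j$ be the projection of $\ell^2(\Gamma)$ onto the span of the reduced words that begin with $z^j$ followed by a letter from $G\setminus\{e\}$. The $P_j$ are pairwise orthogonal. For $y_j=\lambda(z^j)x_i\lambda(z^j)^*$ we have $y_j=P_jy_j+(1-P_j)y_jP_j$, and hence $\|\sum_{j=1}^my_j\|\le2\sqrt m$. Now approximate the $x_i$ by elements of the group ring, and take $s=t_n$ from Theorem~\ref{thm:strong}, with $n$ large.
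\end{proof}

\section{Summary}

\noindent We collect what has been proved, first for the class $\cD$ and then for groups with positive first $\ell^2$-Betti number.

\begin{theorem}\label{thm:A}
Let $G$ be a non-amenable group with an unbounded quasi-cocycle into a multiple of its regular representation. The following are equivalent:
\begin{enumerate}
\item $G$ has no non-trivial finite normal subgroup,
\item $G$ is ICC,
\item $C^*_\lambda(G)$ has a unique tracial state,
\item $C^*_\lambda(G)$ is simple,
\item $G$ has the averaging property of Corollary~\ref{cor:average},
\item $C^*_\lambda(G)$ is selfless,
\item $C^*_\lambda(G,\sigma)$ is selfless for every $2$-cocycle $\sigma$.
\end{enumerate}
When these conditions hold, $C^*_\lambda(G)$ has stable rank one and strict comparison.
\end{theorem}

\noindent Here (i) implies (ii) by Lemma~\ref{lm:icc}. Condition (ii) implies (vii) by Theorems~\ref{thm:free} and~\ref{thm:strong}, and it implies (v) by Corollary~\ref{cor:average}. Clearly (vii) implies (vi). Each of (v) and (vi) implies both (iii) and (iv), by Powers' argument, \cite{Pow}, and by Theorem~\ref{thm:Robert}, respectively. A non-trivial finite normal subgroup yields a non-trivial central projection, so each of (iii) and (iv) implies (i). The last assertion is contained in Theorem~\ref{thm:Robert}.

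\begin{theorem}\label{thm:B}
Let $G$ be a group with $\bet(G)>0$. Then:
\begin{enumerate}
\item $C^*_\lambda(G)$ is a finite direct sum of matrix algebras over selfless $C^*$-algebras, and so it has stable rank one and strict comparison,
\item $G$ satisfies no non-trivial law.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:betti}, $N=\ra(G)$ is finite. The quotient $G/N$ and its subgroups of finite index are ICC and have positive first $\ell^2$-Betti number, so Theorem~\ref{thm:A} applies to all of them.

(i). We use the standard Clifford--Mackey decomposition, cf.\ \cite{RTV}. Choose one simple summand of $\C[N]$ from each $G$-orbit, and a minimal projection $p_i$ in each chosen summand. Then $C^*_\lambda(G)$ is a finite direct sum of matrix algebras over the corners $p_iC^*_\lambda(G)p_i$. Let $H_i\subseteq G/N$ be the stabilizer of the $i$th summand, which has finite index. The space $p_i\C[gN]p_i$ is spanned by a unitary of the corner if $gN\in H_i$, and it is zero otherwise. These unitaries multiply according to a $2$-cocycle $\sigma_i$ on $H_i$, and the faithful trace $\tau_0$ vanishes on those which belong to non-trivial cosets. So the corner is isomorphic to $C^*_\lambda(H_i,\sigma_i)$, which is selfless.

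(ii). A non-trivial law of $G$ is also a law of $G/N$. The group $(G/N)*\mathbb Z$ contains a non-abelian free group, so the law takes some value $\gamma\ne e$ there. Every homomorphism to $G/N$ sends $\gamma$ to $e$, which contradicts Theorem~\ref{thm:strong}(i).
\end{proof}

\noindent Finally, we point out the limits of the method. Theorem~\ref{thm:strong}(i) says that $G$ satisfies no non-trivial identity with constants. Hence $(F,\ep)$-free elements cannot exist for all $F$ and $\ep$ in a direct product of two non-trivial groups, or in a non-trivial group of bounded exponent, although groups of both kinds can be $C^*$-simple. A proof that (a) implies (c) for all groups will therefore need further ideas. By Theorem~\ref{thm:A}, any counterexample must have $\bet(G)=0$, and all of its quasi-cocycles into the regular representation must be bounded.

\end{document}
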